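\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sg}{\sigma_{\Gamma}}
\newcommand{\hR}{h^{\mathrm{Rok}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\actson}{\curvearrowright}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
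\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Gaussian Noise and Sharp Spectral Bounds on Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hayes, for sofic groups, and Seward, for all countable groups, proved that the part of the Koopman representation which is singular to the left regular representation carries no entropy. We find how much entropy the remaining part can carry. For a free action of any countably infinite group, the Shannon entropy needed to approximate a square integrable function is at most the value of Kolmogorov's water-filling formula on the absolutely continuous part of its spectrum. Equality forces Gaussian behavior. The bound is attained at every accuracy precisely when Bernoulli shifts over the group have full Rokhlin entropy, and so for all sofic groups. We deduce that groups with this property satisfy L\"uck's determinant conjecture. Our method also shows that completely positive sofic entropy implies mixing of all orders.
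\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study how much entropy a probability measure-preserving action can have when its spectral data are known. For actions of $\ZZ$ there are two classical answers. The first is qualitative: by Rokhlin--Sina\u\i\ \cite{RS}, functions with singular spectral measure generate a factor of entropy zero. The second is quantitative. Kolmogorov \cite{Ko} expressed the number of bits needed to describe a stationary Gaussian process to a given accuracy in terms of its spectral density, and no process with the same spectrum needs more (see \cite{Be}).

Entropy theory now extends well beyond amenable groups. Bowen \cite{Bo} and Kerr--Li \cite{KL} defined the entropy $h_{\Sigma}(X)$ of an action $\Gamma\actson(X,\mu)$ of a group with a sofic approximation $\Sigma$. Seward \cite{S1} introduced Rokhlin entropy, which is defined for every countable group and bounds sofic entropy from above. The qualitative answer is known in this generality. Hayes \cite[Theorem 1.1]{H1} proved that $h_{\Sigma}(X)\leq 0$ if $X$ is generated by a subrepresentation of $L^{2}(X,\mu)$ which is singular to the left regular representation $\lambda$. Seward \cite{S4} proved that, for a free action of any countably infinite group, such a subrepresentation has outer Rokhlin entropy zero. Both results have relative forms \cite{H2,S4}, and they generalize work of Dooley--Golodets \cite{DG} on amenable groups. None of them gives a bound once a subrepresentation of $\lambda$ is present, however small it is. Our main theorem gives the optimal bound.

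Let $f\in L^{2}(X,\mu;\RR^{k})$. For a partition $\alpha$, let $\sg(\alpha)$ be the $\sigma$-algebra generated by its translates. For $D\geq 0$, let $R_{f}(D)$ be the least $R\in[0,\infty]$ such that for every $\eps>0$ there is a finite partition $\alpha$ of $X$ with
\[H(\alpha)\leq R+\eps,\qquad \|f-\EE_{\sg(\alpha)}f\|_{2}^{2}\leq D+\eps.\]
This is the rate-distortion function which corresponds to Rokhlin entropy.

On the spectral side, write $f=f^{a}+f^{s}$, where $f^{s}$ generates a representation singular to $\lambda$ and $f^{a}$ generates a representation $\cH_{f}$ which embeds into a multiple of $\lambda$. The covariance matrix $[\ip{gf^{a}_{i},g'f^{a}_{j}}]$ defines a positive, possibly unbounded, operator $S_{f}$ on $\ell^{2}(\Gamma)^{\oplus k}$, which we call the \emph{spectral density} of $f$. Let $\nu_{f}$ be its spectral measure with respect to the trace, a measure of mass $k$ on $[0,\infty)$. Precise definitions are in Section \ref{S:rep}. When $\Gamma=\ZZ$ and $k=1$, $\nu_{f}$ is the distribution of the usual spectral density. For $\theta>0$ set
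\[D_{f}(\theta)=\int\min(s,\theta)\,d\nu_{f}(s),\qquad r_{f}(\theta)=\frac12\int\log^{+}(s/\theta)\,d\nu_{f}(s).\]
Borrowing an acronym from \cite{S2}, we call $\Gamma$ an \emph{RBS group} if every Bernoulli shift over $\Gamma$ with finite base has Rokhlin entropy equal to the Shannon entropy of its base. Infinite sofic groups are RBS.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countably infinite group, $\Gamma\actson(X,\mu)$ a free probability measure-preserving action, and $f\in L^{2}(X,\mu;\RR^{k})$.

(i): For every $\theta>0$,
\begin{equation}\label{E:main}
R_{f}(D_{f}(\theta))\leq r_{f}(\theta).
\end{equation}

(ii): If equality holds for some $\theta$, then every real function in the spectral subspace of $\cH_{f}$ corresponding to $(\theta,\infty)$ is a centered Gaussian. If equality holds for arbitrarily small $\theta$, then $(gf^{a})_{g\in\Gamma}$ is a Gaussian process.

(iii): If $\Gamma$ is RBS, then there is a Gaussian function on a Bernoulli shift which has spectral density $S_{f}$ and attains equality in \eqref{E:main} for every $\theta$. If $\Gamma$ is not RBS, then for i.i.d.\ standard Gaussians the inequality is strict for all small $\theta$.
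\end{theorem}

The theorems of Hayes and Seward stated above are the case $S_{f}=0$. We record this along with two quantitative consequences. Here $h(\cdot)$ is outer Rokhlin entropy, $\dim_{\Gamma}$ is von Neumann dimension, and $\det$ is the Fuglede--Kadison determinant for the trace of total mass $k$.

\begin{cor}\label{C:bounds}
Let $\Gamma\actson(X,\mu)$ and $f$ be as in Theorem \ref{T:main}.

(i): If $\cH\subseteq L^{2}(X,\mu)$ is a subrepresentation singular to $\lambda$, then $h(\cH)=0$.

(ii): We have $\displaystyle\limsup_{D\to0}\frac{R_{f}(D)}{\frac12\log(1/D)}\leq\dim_{\Gamma}\cH_{f}$.

(iii): If $f$ takes values in $\ZZ^{k}$, then $\displaystyle h(f)\leq\frac12\log\det(1+2\pi\ee S_{f})+\frac{k}{12}$.

If $\Gamma$ is sofic and $\cH$, respectively $f$, generates the action, then the bounds in (i) and (iii) hold for $h_{\Sigma}(X)$, whether or not the action is free.
\end{cor}

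Because these estimates hold for all groups, they have algebraic content. Seward \cite{S2} showed that RBS groups satisfy Gottschalk's surjunctivity conjecture and Kaplansky's direct finiteness conjecture. We add L\"uck's determinant conjecture \cite[Chapter 13]{Lu}, which Elek--Szab\'o \cite{ES} proved for sofic groups.

\begin{cor}\label{C:det}
Let $\Gamma$ be an RBS group, $A$ a finite matrix over $\ZZ(\Gamma)$, and $\nu$ the spectral measure of $A^{*}A$. Then
\[\int_{(0,\infty)}\log s\,d\nu(s)\geq0.\]
\end{cor}

A counterexample to the determinant conjecture was recently announced in \cite{OAI}. By Corollary \ref{C:det} the group in question is not RBS, so both cases of Theorem \ref{T:main}(iii) would occur. None of our proofs uses this.

Hayes and Seward deduce from their theorems that completely positive entropy implies mixing. Correlations of higher order are not determined by the Koopman representation, and mixing does not control them even for $\ZZ^{2}$ \cite{Le}. Our method does control them.

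\begin{theorem}\label{T:mixing}
Let $\Gamma$ be a countably infinite group and $\Gamma\actson(X,\mu)$ a probability measure-preserving action.

(i): If the action is free, then it is mixing of all orders over its outer Rokhlin Pinsker algebra.

(ii): If $\Gamma$ has a sofic approximation $\Sigma$, then the action is mixing of all orders over some factor $Y$ with $h_{\Sigma}(Y)\leq0$. In particular, if every nontrivial factor has positive entropy with respect to $\Sigma$, then the action is mixing of all orders.
\end{theorem}

For amenable groups, Rudolph--Weiss \cite{RW} prove more: completely positive entropy implies that $|F|^{-1}H(\bigvee_{g\in F}g\alpha)$ is close to $H(\alpha)$ for all sufficiently spread out finite sets $F$, regardless of their size. Theorem \ref{T:mixing} gives this only for sets of bounded size. We have neither proved nor disproved the full statement for nonamenable groups.

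Let us describe the method and its sources. Hayes counts microstates, and Seward conditions on a past built from an ordering of the orbits. We instead add independent Gaussian noise to each translate of a function and ask how much entropy is needed to produce the result. A faint signal is cheap to produce, by a sampling scheme of Li--El Gamal \cite{LE}. Strengthening the signal in small increments, as in the work of Guo--Shamai--Verd\'u \cite{GSV} on mutual information, bounds the total cost by an integral of estimation errors (Theorem \ref{T:mmse}). These errors are bounded by functional calculus, and the auxiliary randomness is then removed by an argument of Ab\'ert--Weiss \cite{AW}.

The closest earlier quantitative results are Seward's upper bound for Rokhlin entropy by a random past \cite{S3}, where erasures play the role of our noise, and Austin's Szeg\H{o} theorems for unitary representations \cite{Au2}, where the same spectral density appears. Together they point toward an estimate like Corollary \ref{C:bounds}(iii). They do not construct partitions approximating a real-valued function, which is the content of Theorem \ref{T:main}.

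\section{Preliminaries}

\subsection{Notational Remarks}

Throughout, $\Gamma$ is a countably infinite group with identity $e$. Actions are measure-preserving actions on standard probability spaces, and null sets are ignored. We write $\cB_{X}$ for the $\sigma$-algebra of $X$ and $(gf)(x)=f(g^{-1}x)$. For $\RR^{k}$-valued $f$ we set $\|f\|_{2}^{2}=\sum_{j}\|f_{j}\|_{2}^{2}$. Logarithms are natural.

If $\cC$ is a collection of sets, partitions or functions, then $\sg(\cC)$ is the smallest invariant $\sigma$-algebra for which they are measurable. Conditional expectation on $\cF$ is denoted $\EE_{\cF}$. A function with countably many values is identified with the partition it defines. Objects on $X$ are regarded as objects on $X\times Y$ without comment.

A \emph{Bernoulli shift} is a space $B=(\Omega,\omega)^{\Gamma}$ with $(gb)(\gamma)=b(g^{-1}\gamma)$. It is free and ergodic unless $\omega$ is a point mass. A product of Bernoulli shifts is a Bernoulli shift. We write $B_{0}$ for the Bernoulli shift whose base is the uniform measure on two points.

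\subsection{Preliminaries on Rokhlin Entropy}

\begin{definition}
Let $\Gamma\actson(X,\mu)$, let $\cI$ be the $\sigma$-algebra of invariant sets, and let $\cF$ be an invariant $\sigma$-algebra. The \emph{outer Rokhlin entropy} of $\cC$ relative to $\cF$ is
\[h(\cC\,|\,\cF)=\inf\{H(\alpha\,|\,\cF\vee\cI):\alpha\text{ is a countable partition and }\sg(\cC)\subseteq\sg(\alpha)\vee\cF\vee\cI\}.\]
We omit $\cF$ when it is trivial, and write $h_{X}$ if the ambient space needs to be specified. The \emph{Rokhlin entropy} of the action is $\hR(X)=h_{X}(\cB_{X})$.
\end{definition}

We use the following known results.

\begin{theorem}\label{T:known}
(i) \cite{AS}: If $\cF$ and $\cF_{1}\subseteq\cF_{2}\subseteq\cdots$ are invariant $\sigma$-algebras and $\sg(\cC)\subseteq\cF\vee\bigvee_{n}\cF_{n}$, then
\[h(\cC\,|\,\cF)\leq h(\cF_{1}\,|\,\cF)+\sum_{n\geq2}h(\cF_{n}\,|\,\cF_{n-1}\vee\cF).\]

(ii) \cite{ST}: For every free action and $\eps>0$ there is a two-piece partition of entropy less than $\eps$ which generates a free factor.

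(iii) \cite{Bo,AS,Au1}: If $\Sigma$ is a sofic approximation, then every action satisfies $h_{\Sigma}(X)\leq\hR(X)$ and $h_{\Sigma}(X\times B_{0})=h_{\Sigma}(X)+\log2$.

(iv) \cite{S2}: There is $h_{\sup}\in[0,\infty]$, depending only on $\Gamma$, such that $\hR((\Omega,\omega)^{\Gamma})=\min(H(\omega),h_{\sup})$ whenever $H(\omega)<\infty$.
\end{theorem}

By (i), $h(\cdot\,|\,\cF)$ is countably subadditive, and for countable partitions $\alpha,\xi$ we have
\begin{equation}\label{E:sub}
h(\xi\,|\,\cF)\leq H(\alpha)+H(\xi\,|\,\sg(\alpha)\vee\cF),\qquad h(\cC)\leq h(\cF)+h(\cC\,|\,\cF).
\end{equation}
In particular there is a largest invariant $\sigma$-algebra $\Pi$ with $h(\Pi)=0$, the \emph{outer Rokhlin Pinsker algebra}. By (i) we also have $\hR(X\times B_{0})\leq h_{X\times B_{0}}(\cB_{X})+\log2$, so (iii) gives
\begin{equation}\label{E:sofic}
h_{\Sigma}(X)\leq h_{X\times B_{0}}(\cB_{X}).
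\end{equation}
Since $X\times B_{0}$ is always free, this will let us treat the sofic entropy of actions which are not free.

\begin{lemma}\label{L:zero}
Let $v\in L^{2}(X,\mu)$ and let $\cF$ be an invariant $\sigma$-algebra. Suppose that for every $\eps>0$ there is a partition $\beta$ with $H(\beta)<\eps$ and $\|v-\EE_{\sg(\beta)\vee\cF}v\|_{2}<\eps$. Then $h(v\,|\,\cF)=0$.
\end{lemma}

\begin{proof}
Choose $\beta_{n}$ for $2^{-n}\eps$. Then $v$ is measurable for $\cF\vee\bigvee_{n}\sg(\beta_{n})$, so $h(v\,|\,\cF)\leq\sum_{n}H(\beta_{n})\leq\eps$.
\end{proof}

\begin{lemma}\label{L:RBS}
Let $\Gamma$ be RBS, $B=(\Omega,\omega)^{\Gamma}$, and let $w$ be a function of $b(e)$ with countably many values. Then $h_{B}(w)=H(w)$.
\end{lemma}

\begin{proof}
We must show $h_{B}(w)\geq H(w)$, and by monotonicity we may assume that $w$ has a finite range $L$. Replacing $\Omega$ by $\Omega\times[0,1]$ can only decrease $h_{B}(w)$. So we may assume that $\Omega=L\times[0,1]$ with a product measure, and that $w$ is the first coordinate. Let $q_{n}$ be the $n$th dyadic partition of the second coordinate, and $B_{n}$ the factor generated by $w\vee q_{n}$.

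Suppose $w$ is $\sg(\alpha)$-measurable, and let $\eps>0$. There are a finite coarsening $\alpha_{0}$ of $\alpha$ and a finite $F\subseteq\Gamma$ with $H(w\,|\bigvee_{g\in F}g\alpha_{0})<\eps$. For large $n$ we can approximate $\alpha_{0}$ by a partition $\alpha'$ of $B_{n}$ with $H(\alpha')<H(\alpha)+\eps$ and $H(w\,|\,\sg(\alpha'))<\eps$. Applying \eqref{E:sub} in $B_{n}$,
\[H(w)+H(q_{n})=\hR(B_{n})\leq H(\alpha'\vee q_{n})+\eps\leq H(\alpha)+H(q_{n})+2\eps.\]
Thus $H(w)\leq H(\alpha)$.
\end{proof}

\section{Entropy in the Presence of Noise}

\begin{definition}
An $\RR^{k}$-valued function $N$ on an extension of $X$ is a \emph{white noise over $X$} if the variables $gN_{j}$, for $g\in\Gamma$ and $1\leq j\leq k$, are independent standard Gaussians which are jointly independent of $\cB_{X}$. For $u\in L^{2}(X,\mu;\RR^{k})$ and $t\geq0$ set
\[m_{u}(t)=\|u-\EE_{\sg(\sqrt t\,u+N)}u\|_{2}^{2}.\]
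\end{definition}

This depends only on the law of $(gu)_{g\in\Gamma}$. It is nonincreasing in $t$, because an observation at time $t'<t$ can be obtained from one at time $t$ by rescaling and adding independent noise.

The goal of this section is to produce $u+N$ from a Bernoulli shift and a partition of entropy about $\frac12\int_{0}^{1}m_{u}(t)\,dt$, and then to dispense with the Bernoulli shift. We begin with the sampling scheme of Li--El Gamal \cite{LE}, whose short proof we include.

\begin{lemma}\label{L:poisson}
Let $Q$ and $P=wQ$ be probability measures on $\RR^{n}$, with $w>0$. Let $Y_{1},Y_{2},\dots$ be i.i.d.\ with law $Q$, and let $\tau_{1}<\tau_{2}<\cdots$ be an independent Poisson process of rate one on $(0,\infty)$. Almost surely a unique index $J$ minimizes $\tau_{i}/w(Y_{i})$. Moreover $Y_{J}$ has law $P$, and
\[\EE\log J\leq\int\log w\,dP+\log2.\]
\end{lemma}

\begin{proof}
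The points $(Y_{i},\tau_{i})$ form a Poisson process of intensity $Q\times dt$. Hence the points $(Y_{i},\tau_{i}/w(Y_{i}))$ form one of intensity $P\times dt$. So $J$ exists, $Y_{J}$ has law $P$, and $\Theta=\tau_{J}/w(Y_{J})$ is an exponential variable of mean one independent of $Y_{J}$.

Given $(Y_{J},\Theta)$, the other points $(Y_{i},\tau_{i})$ form a Poisson process whose intensity is the restriction of $Q\times dt$ to $\{t>\Theta w(y)\}$. Exactly $J-1$ of them have $t<\tau_{J}$, so the conditional mean of $J-1$ is at most $\tau_{J}=\Theta w(Y_{J})$. Thus $\EE[J\,|\,Y_{J}]\leq1+w(Y_{J})$. By two applications of Jensen's inequality,
\[\EE\log J\leq\int\log w\,dP+\int\log(1+1/w)\,dP\leq\int\log w\,dP+\log2.\qedhere\]
\end{proof}

If $Q$ is the standard Gaussian measure and $P$ is its translate by $v$, then $\int\log w\,dP=|v|^{2}/2$. The extra term $\log2$ becomes negligible if we sample many coordinates at once.

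\begin{lemma}\label{L:simulate}
Let $\Gamma\actson(X,\mu)$, $u\in L^{2}(X,\mu;\RR^{k})$ and $\eps>0$. There are a Bernoulli shift $B$, a countable partition $\alpha$ of $X\times B$, and a function $N$ on $X\times B$ which is a white noise over $X$, such that
\[H(\alpha)\leq\tfrac12\|u\|_{2}^{2}+\eps\]
and $u+N$ is measurable for $\sg(\alpha)\vee\cB_{B}$.
\end{lemma}

\begin{proof}
Fix $p\in(0,1)$. The label at $g\in\Gamma$ of a point of $B$ consists of the following independent data: a mark, present with probability $p$; a Poisson process $(\tau_{g,i})_{i\geq1}$ of rate one; and independent standard Gaussian vectors $Y_{g,i}(\gamma)\in\RR^{k}$ for $i\geq1$ and $\gamma\in\Gamma$.

Enumerate $\Gamma$ as $t_{1}=e,t_{2},\dots$. For $\gamma\in\Gamma$ let $c(\gamma)$ be the first marked element of the sequence $\gamma t_{1},\gamma t_{2},\dots$. The cells $C_{g}=c^{-1}(g)$, for $g$ marked, partition $\Gamma$. If $g$ is not marked then $C_{g}$ is empty. By invariance,
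\[\EE|C_{e}|=\sum_{\gamma}\PP(c(\gamma)=e)=\sum_{\gamma}\PP(c(e)=\gamma^{-1})=1,\]
so all cells are finite almost surely.

Fix $x\in X$ and the marks. For each marked $g$, apply Lemma \ref{L:poisson} with $Q$ the standard Gaussian measure on $(\RR^{k})^{C_{g}}$ and $P$ its translate by $(u(\gamma^{-1}x))_{\gamma\in C_{g}}$. Use the samples $(Y_{g,i}(g^{-1}\gamma))_{\gamma\in C_{g}}$ and the times $\tau_{g,i}$. Let $J_{g}$ be the resulting index, and set
\[y_{\gamma}=Y_{g,J_{g}}(g^{-1}\gamma)\qquad\text{for }\gamma\in C_{g}.\]
Set $J_{g}=0$ if $g$ is not marked. The construction commutes with left translation, so $J_{g}=gJ_{e}$ and $y_{\gamma}=\gamma y_{e}$ as functions on $X\times B$.

Different cells use independent data. So, given $x$ and the marks, the vectors $y_{\gamma}-u(\gamma^{-1}x)$ are independent standard Gaussians. Thus $N=y_{e}-u$ is a white noise over $X$. Let $\alpha$ be the partition defined by $J_{e}$. Then $u+N=y_{e}$ is measurable for $\sg(\alpha)\vee\cB_{B}$.

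Since $C_{e}$ is independent of $x$ and $\EE|C_{e}|=1$, Lemma \ref{L:poisson} gives
\[\EE[1_{\{J_{e}\geq1\}}\log J_{e}]\leq\tfrac12\|u\|_{2}^{2}+p\log2.\]
For $s>1$, use Gibbs' inequality to compare the law of $J_{e}$ given $J_{e}\geq1$ with the probability vector $(n^{-s}/\zeta(s))_{n\geq1}$. We obtain
\[H(\alpha)\leq H(p,1-p)+s\left(\tfrac12\|u\|_{2}^{2}+p\log2\right)+p\log\zeta(s).\]
Take $s$ close to $1$ and then $p$ small.
\end{proof}

Lemma \ref{L:simulate} ignores the correlations between the translates of $u$. To exploit them we apply it repeatedly, each time only to the part of $u$ which cannot yet be predicted.

\begin{theorem}\label{T:mmse}
Lemma \ref{L:simulate} remains true with the bound
\[H(\alpha)\leq\frac12\int_{0}^{1}m_{u}(t)\,dt+\eps.\]
\end{theorem}

\begin{proof}
Fix $n\in\NN$. For $1\leq i\leq n$ we construct spaces $X_{i}=X_{i-1}\times B_{i}$, with $X_{0}=X$, partitions $\alpha_{i}$ of $X_{i}$, and functions $N_{i}$ on $X_{i}$ which are white noises over $X_{i-1}$. They will have the property that $y_{i}=n^{-1/2}u+N_{i}$ is measurable for
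\[\cG_{i}=\sg(\alpha_{1},\dots,\alpha_{i})\vee\cB_{B_{1}\times\dots\times B_{i}}.\]
Let $\cG_{0}$ be trivial. Suppose that $0\leq i<n$ and that $i$ steps have been carried out. If $i\geq1$, then $i^{-1/2}(y_{1}+\dots+y_{i})$ is the sum of $\sqrt{i/n}\,u$ and a white noise over $X$. Therefore
\[\|u-\EE_{\cG_{i}}u\|_{2}^{2}\leq m_{u}(i/n),\]
and this also holds for $i=0$. Apply Lemma \ref{L:simulate} on $X_{i}$ to $n^{-1/2}(u-\EE_{\cG_{i}}u)$. We get $B_{i+1},\alpha_{i+1},N_{i+1}$ with
\[H(\alpha_{i+1})\leq\frac{m_{u}(i/n)+\eps}{2n}.\]
Since $\EE_{\cG_{i}}u$ is $\cG_{i}$-measurable, $y_{i+1}$ is $\cG_{i+1}$-measurable.

Finally let $B=\prod_{i}B_{i}$, $\alpha=\bigvee_{i}\alpha_{i}$ and $N=n^{-1/2}\sum_{i}N_{i}$. Then $u+N=n^{-1/2}\sum_{i}y_{i}$ is $\cG_{n}$-measurable. As $m_{u}$ is bounded and monotone, its Riemann sums converge to its integral, and we may take $n$ large.
\end{proof}

We now remove the Bernoulli shift. This is where freeness is used. The proof is the random labelling argument of \cite{AW}, carried out on a factor of small entropy as in \cite{S3}.

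\begin{proposition}\label{P:derandomize}
Let $\Gamma\actson(X,\mu)$ be free, $\cF\subseteq\cB_{X}$ an invariant $\sigma$-algebra, and $f\in L^{2}(X,\mu;\RR^{k})$. Let $B=(\Omega,\omega)^{\Gamma}$, let $\alpha$ be a countable partition of $X\times B$, and let $f'$ be square integrable and measurable for $\sg(\alpha)\vee\cB_{B}\vee\cF$. Then for every $\eps>0$ there is a finite partition $\beta$ of $X$ with
\[H(\beta)\leq H(\alpha)+\eps,\qquad\|f-\EE_{\sg(\beta)\vee\cF}f\|_{2}^{2}\leq\|f-f'\|_{2}^{2}+\eps.\]
\end{proposition}

\begin{proof}
Approximate $f'$ by a bounded function of finitely many translates of a finite coarsening of $\alpha$, finitely many coordinates of $b\in B$, and finitely many sets in $\cF$. Then approximate this coarsening by a partition depending only on $x$ and finitely many coordinates of $b$. These steps increase $H(\alpha)$ and $\|f-f'\|_{2}$ by arbitrarily little. So we may assume that $\alpha$ is finite, that $f'$ has the form just described, and that both are Borel functions of $(x,b|_{F})$ for a finite $F\subseteq\Gamma$.

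By Theorem \ref{T:known}(ii), choose a finite partition $\beta_{0}$ with $H(\beta_{0})<\eps/2$ which generates a free factor. Let $\delta>0$. The factor is free, hence nonatomic. So it has a countable partition into sets of measure less than $\delta$, each disjoint from its translates by $F^{-1}F\setminus\{e\}$. View this partition as a map $c\colon X\to\NN$. Then $g\mapsto c(g^{-1}x)$ is injective on $F$ for almost every $x$. Let $\xi=(\xi_{n})_{n\in\NN}$ be i.i.d.\ with law $\omega$, and define
\[b_{\xi}\colon X\to B,\qquad b_{\xi}(x)(g)=\xi_{c(g^{-1}x)}.\]
For each $\xi$ this map is equivariant and $\sg(\beta_{0})$-measurable. For almost every $x$, the law of $b_{\xi}(x)|_{F}$ is $\omega^{F}$.

For $\Psi\in L^{1}(X\times\Omega^{F})$ put $I_{\Psi}(\xi)=\int\Psi(x,b_{\xi}(x)|_{F})\,d\mu(x)$. Then $\EE I_{\Psi}=\int\Psi$ and $\EE|I_{\Psi}|\leq\|\Psi\|_{1}$. The integrands at $x$ and $x'$ are independent unless $c(g^{-1}x)=c(\gamma^{-1}x')$ for some $g,\gamma\in F$. The set of such pairs has measure at most $|F|^{2}\delta$. So for bounded $\Psi$ the variance of $I_{\Psi}$ is at most $\|\Psi\|_{\infty}^{2}|F|^{2}\delta$. By truncation, $I_{\Psi}\to\int\Psi$ in probability as $\delta\to0$ for every integrable $\Psi$.

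Apply this to $|f-f'|^{2}$ and to the indicators of the atoms of $\alpha$. We find $\delta$ and $\xi$ such that the pullbacks $\alpha_{\xi},f'_{\xi}$ under the equivariant map $x\mapsto(x,b_{\xi}(x))$ satisfy
\[H(\alpha_{\xi})\leq H(\alpha)+\eps/2,\qquad\|f-f'_{\xi}\|_{2}^{2}\leq\|f-f'\|_{2}^{2}+\eps.\]
By the form of $f'$, the function $f'_{\xi}$ is measurable for $\sg(\alpha_{\xi}\vee\beta_{0})\vee\cF$. Take $\beta=\alpha_{\xi}\vee\beta_{0}$.
\end{proof}

\section{Spectral Bounds and Their Consequences}

\subsection{Preliminaries on Spectral Densities}\label{S:rep}

Let $\cE=\ell^{2}(\Gamma)^{\oplus k}$, with the representation $\lambda^{\oplus k}$. Let $\delta_{j}$ be the point mass at $e$ in the $j$th summand, and $\cE_{0}$ the span of the vectors $g\delta_{j}$. The commutant $\cM$ of $\lambda^{\oplus k}$ has the faithful normal trace $\Tr(A)=\sum_{j}\ip{A\delta_{j},\delta_{j}}$. For positive invertible $A,C\in\cM$, multiplicativity of the Fuglede--Kadison determinant (see \cite[Chapter 3]{Lu}) says that
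\begin{equation}\label{E:FK}
\Tr\log(A^{1/2}CA^{1/2})=\Tr\log A+\Tr\log C.
\end{equation}

Two representations are \emph{singular} if they have no isomorphic nonzero subrepresentations. By polar decomposition, this is equivalent to the absence of nonzero bounded intertwiners. There is a decomposition $L^{2}(X,\mu)=\cL_{a}\oplus\cL_{s}$, where $\cL_{a}$ embeds into $\lambda^{\oplus\infty}$ and $\cL_{s}$ is singular to $\lambda$ (see \cite[Section 4.1]{H1}). Since there are no intertwiners between the two types, $\cL_{s}$ contains every subrepresentation singular to $\lambda$, and $\cL_{a}$ contains every one which embeds into $\lambda^{\oplus\infty}$. In particular both spaces are closed under complex conjugation. So each $f\in L^{2}(X,\mu;\RR^{k})$ splits as $f=f^{a}+f^{s}$, with real-valued coordinates in $\cL_{a}$ and $\cL_{s}$ respectively.

Define an equivariant linear map $T_{f}\colon\cE_{0}\to L^{2}(X,\mu)$ by $T_{f}(g\delta_{j})=gf_{j}$. If $N$ is a white noise over $X$, then $T_{N}$ extends to an isometry on $\cE$ whose range is orthogonal to $L^{2}(X,\mu)$.

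\begin{lemma}\label{L:closable}
(i): The operator $T_{f^{a}}$ is closable.

(ii): If $N$ is a white noise over $X$ and $\eta>0$, then $f^{s}$ is measurable for $\sg(\eta f^{s}+N)$.
\end{lemma}

\begin{proof}
(i): Regard $\cL_{a}$ as a subspace of $\ell^{2}(\Gamma)^{\oplus\infty}$. For each standard basis vector $v$, the function $g\mapsto\ip{gf_{j}^{a},v}$ is square summable. So the adjoint of $T_{f^{a}}$ is densely defined.

(ii): Let $\cH$ be the closure of the range of $T_{f^{s}}$, and let $G\subseteq\cE\oplus\cH$ be the closure of its graph. Both projections of $G$ have dense range, so both coordinate projections are injective on the invariant subspace $G^{\perp}$. By polar decomposition, $G^{\perp}$ embeds into both $\cE$ and $\cH$. Singularity forces $G^{\perp}=0$. Hence for each $j$ there are $a_{n}\in\cE_{0}$ with $a_{n}\to0$ and $T_{f^{s}}a_{n}\to f^{s}_{j}$. Then $T_{\eta f^{s}+N}\,a_{n}\to\eta f^{s}_{j}$.
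\end{proof}

\begin{definition}
Let $US_{f}^{1/2}$ be the polar decomposition of the closure of $T_{f^{a}}$. We call $S_{f}$ the \emph{spectral density} of $f$, and put $\nu_{f}(E)=\Tr(1_{E}(S_{f}))$ for Borel $E\subseteq[0,\infty)$.
\end{definition}

The operator $S_{f}$ is affiliated with $\cM$, and $\cE_{0}$ is a core for $S_{f}^{1/2}$. The partial isometry $U$ is equivariant and maps $(\ker S_{f})^{\perp}$ onto the representation $\cH_{f}$ generated by $f^{a}$. Both $U$ and $S_{f}$ commute with complex conjugation. We have
\[f^{a}_{j}=US_{f}^{1/2}\delta_{j},\qquad\int s\,d\nu_{f}(s)=\|f^{a}\|_{2}^{2},\qquad\nu_{f}((0,\infty))=\dim_{\Gamma}\cH_{f}.\]
The spectral subspace in Theorem \ref{T:main}(ii) is the range of $U1_{(\theta,\infty)}(S_{f})$. Note that $S_{f}$ does not change when we pass to an extension of $X$. Note also that if $V\colon\cE\to L^{2}(X,\mu)$ is bounded, equivariant and commutes with conjugation, then $(V\delta_{j})_{j}$ has no singular part and has spectral density $V^{*}V$.

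\subsection{Proof of the Main Inequality}

\begin{proof}[Proof of Theorem \ref{T:main}(i)]
Write $S=S_{f}$ and $\nu=\nu_{f}$. Set
\[\psi(s)=\sqrt{\max(s/\theta-1,0)},\qquad u=(U\psi(S)\delta_{j})_{j=1}^{k}\in L^{2}(X,\mu;\RR^{k}).\]
Let $t>0$, let $N$ be any white noise over $X$, and put $y=\sqrt t\,u+N$. For $a\in\dom\psi(S)$ define
\[Wa=\sqrt t\,U\psi(S)a+T_{N}a.\]
Then $W=T_{y}$ on $\cE_{0}$. The graph norms of $\psi(S)$ and $S^{1/2}$ are equivalent, so $\cE_{0}$ is a core for $\psi(S)$. Hence every $Wa$ is $\sg(y)$-measurable.

Let $\phi\in L^{2}(\nu)$ be real with $\phi(0)=0$, and put $\kappa=\sqrt t\,\psi\phi/(1+t\psi^{2})$. Both $\kappa$ and $\psi\kappa$ are in $L^{2}(\nu)$, and
\[U\phi(S)\delta_{j}-W\kappa(S)\delta_{j}=U\Big(\frac{\phi}{1+t\psi^{2}}\Big)(S)\delta_{j}-T_{N}\kappa(S)\delta_{j}.\]
The two terms on the right are orthogonal. Therefore
\begin{equation}\label{E:linear}
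\sum_{j}\|U\phi(S)\delta_{j}-W\kappa(S)\delta_{j}\|_{2}^{2}=\int\frac{\phi^{2}+t\psi^{2}\phi^{2}}{(1+t\psi^{2})^{2}}\,d\nu=\int\frac{\phi^{2}}{1+t\psi^{2}}\,d\nu.
\end{equation}
Taking $\phi=\psi$ gives
\begin{equation}\label{E:mbound}
m_{u}(t)\leq\int\frac{\psi^{2}}{1+t\psi^{2}}\,d\nu,\qquad\text{so}\qquad\frac12\int_{0}^{1}m_{u}(t)\,dt\leq\frac12\int\log(1+\psi^{2})\,d\nu=r_{f}(\theta).
\end{equation}
Taking $\phi(s)=\sqrt s$ and $t=1$ gives
\begin{equation}\label{E:dbound}
\|f^{a}-\EE_{\sg(u+N)}f^{a}\|_{2}^{2}\leq\int\frac{s}{\max(s/\theta,1)}\,d\nu(s)=D_{f}(\theta).
\end{equation}

Let $\eps>0$. Apply Lemma \ref{L:simulate} to $\eta f^{s}$ with $\eta$ small, and use Lemma \ref{L:closable}(ii). We get a Bernoulli shift $B_{1}$ and a partition $\alpha_{1}$ of $X\times B_{1}$, with $H(\alpha_{1})<\eps$, such that $f^{s}$ is measurable for $\sg(\alpha_{1})\vee\cB_{B_{1}}$. Next apply Theorem \ref{T:mmse} to $u$ on $X\times B_{1}$, obtaining $B_{2},\alpha_{2}$ and $N$. The function
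\[f'=f^{s}+\EE_{\sg(u+N)}f^{a}\]
is measurable for $\sg(\alpha_{1}\vee\alpha_{2})\vee\cB_{B_{1}\times B_{2}}$, and $\|f-f'\|_{2}^{2}\leq D_{f}(\theta)$ by \eqref{E:dbound}. Since $\eps$ is arbitrary, Proposition \ref{P:derandomize} and \eqref{E:mbound} show that
\begin{equation}\label{E:chain}
R_{f}(D_{f}(\theta))\leq\frac12\int_{0}^{1}m_{u}(t)\,dt\leq r_{f}(\theta).
\end{equation}
This proves \eqref{E:main}.
\end{proof}

The equality case rests on the classical principle that a signal in Gaussian noise has a linear conditional expectation only if it is Gaussian.

\begin{proof}[Proof of Theorem \ref{T:main}(ii)]
Keep the notation above. If equality holds in \eqref{E:chain}, then the first inequality in \eqref{E:mbound} is an equality for some $t\in(0,1)$. Fix this $t$. The estimator in \eqref{E:linear} with $\phi=\psi$ then has the least possible error, so it equals $\EE_{\sg(y)}u$. Put $C=(1+t\psi(S)^{2})^{-1}$. Since $N=y-\sqrt t\,u$, we find that $\EE_{\sg(y)}N_{j}=WC\delta_{j}$. The operators $\EE_{\sg(y)}T_{N}$ and $WC$ are bounded and equivariant, and they agree on each $\delta_{j}$. So they are equal.

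Let $a\in\dom S$ be real, let $b=C^{-1}a\in\cE$, and set $\chi(r)=\EE\exp(irWa)$ for $r\in\RR$. Then $\EE_{\sg(y)}T_{N}b=Wa$. Gaussian integration by parts, performed conditionally on $\cB_{X}$, gives
\[-i\chi'(r)=\EE[Wa\exp(irWa)]=\EE[T_{N}b\,\exp(irWa)]=ir\ip{a,b}\chi(r).\]
Hence $\chi(r)=\exp(-r^{2}\ip{a,b}/2)$. Dividing by the characteristic function of the independent Gaussian $T_{N}a$, we see that $U\psi(S)a$ is a centered Gaussian.

These functions are dense among the real functions in the range of $U1_{(\theta,\infty)}(S)$, and $L^{2}$-limits of centered Gaussians are centered Gaussians. This proves the first assertion. The second follows because these ranges increase to a dense subspace of $\cH_{f}$ as $\theta\to0$.
\end{proof}

\subsection{Sharpness and Applications}

To pass from approximation to entropy we use the function $\vartheta(\theta)=\sum_{n\in\ZZ}\exp(-n^{2}/2\theta)$. Poisson summation gives
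\[\sum_{n\in\ZZ}\exp(-(n-x)^{2}/2\theta)=\sqrt{2\pi\theta}\sum_{m\in\ZZ}\exp(-2\pi^{2}\theta m^{2})\cos(2\pi mx).\]
So the left side is at most $\vartheta(\theta)$ for all $x\in\RR$, and $\vartheta(\theta)/\sqrt{2\pi\theta}\to1$ as $\theta\to\infty$.

\begin{lemma}\label{L:integer}
Let $\Gamma\actson(X,\mu)$ be free and $\cF$ an invariant $\sigma$-algebra. Let $w,w',v\in L^{2}(X,\mu;\RR^{k})$, where $w$ takes values in $\ZZ^{k}$ and $w'$ is $\cF$-measurable. Then for every $\theta>0$,
\[h(w\,|\,\cF)\leq r_{v}(\theta)+k\log\vartheta(\theta)+\frac{1}{2\theta}\left(\sqrt{D_{v}(\theta)}+\|w-w'-v\|_{2}\right)^{2}.\]
\end{lemma}

\begin{proof}
Let $\alpha$ be a finite partition, $\cG=\sg(\alpha)\vee\cF$, and $w''=w'+\EE_{\sg(\alpha)}v$. Use Gibbs' inequality to compare the conditional law of $w$ given $\cG$ with the probability vector on $\ZZ^{k}$ proportional to $\exp(-|n-w''|^{2}/2\theta)$. This gives
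\[H(w\,|\,\cG)\leq k\log\vartheta(\theta)+\frac{\|w-w''\|_{2}^{2}}{2\theta}.\]
By \eqref{E:sub}, $h(w\,|\,\cF)\leq H(\alpha)+H(w\,|\,\cG)$. Now choose $\alpha$ by applying Theorem \ref{T:main}(i) to $v$, and use the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:bounds}]
(i): Let $v$ be the real or imaginary part of an element of $\cH$. Then $v\in\cL_{s}$, so $S_{v}=0$, and \eqref{E:main} says that $R_{v}(0)=0$. By Lemma \ref{L:zero}, $h(v)=0$. Apply countable subadditivity to a dense sequence in $\cH$.

(ii): For $0<D\leq k$ take $\theta=D/k$. Then $D_{f}(\theta)\leq D$, so
\[R_{f}(D)\leq r_{f}(\theta)\leq\tfrac12\dim_{\Gamma}(\cH_{f})\log(k/D)+r_{f}(1).\]

(iii): Apply Lemma \ref{L:integer} with $w=v=f$, $w'=0$, $\cF$ trivial and $\theta=1/2\pi$. We have $\min(x,1)+\log^{+}x\leq\log(1+\ee x)$ for $x\geq0$. Hence
\[r_{f}(\theta)+\frac{D_{f}(\theta)}{2\theta}\leq\frac12\int\log(1+2\pi\ee s)\,d\nu_{f}(s)=\frac12\log\det(1+2\pi\ee S_{f}).\]
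Also $\vartheta(1/2\pi)=1.0864\ldots<\exp(1/12)$.

For the final assertion, apply (i) and (iii) in the free action $X\times B_{0}$ and use \eqref{E:sofic}.
\end{proof}

The lower bound in Theorem \ref{T:main} follows from the upper bound. If a Gaussian function could be approximated too cheaply, then encoding the error would give a description of a Bernoulli shift which is too short.

\begin{proof}[Proof of Theorem \ref{T:main}(iii)]
Let $S=S_{f}$. Let $B$ be the Bernoulli shift whose base is $\RR^{k}$ with the standard Gaussian measure, and let $\xi(b)=b(e)$. The Gaussian function $(T_{\xi}S^{1/2}\delta_{j})_{j}$ on $B$ has spectral density $S$, because $\cE_{0}$ is a core for $S^{1/2}$. From now on $f$ denotes this function.

Suppose that $\Gamma$ is RBS. Let $\alpha$ be a finite partition of $B$, and set
\[\cF=\sg(\alpha),\qquad V=(1-\EE_{\cF})T_{\xi},\qquad C=V^{*}V\in\cM.\]
Note that $0\leq C\leq1$.

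\emph{Step 1: We show that $\Tr\log C\geq-2H(\alpha)$.} For $L>0$ let $w$ be the point of $\ZZ^{k}$ nearest to $L\xi$. By Jensen's inequality on each unit cube, $H(w)$ is at least the differential entropy of $L\xi$, which is $\frac k2\log(2\pi\ee L^{2})$. Set $w'=L\EE_{\cF}\xi$ and $v=L\xi-w'$. Then $S_{v}=L^{2}C$ and $\|w-w'-v\|_{2}\leq\sqrt k/2$. For $\kappa>0$ we have $D_{v}(\kappa)\leq k\kappa$ and
\[r_{v}(\kappa)=\frac k2\log(L^{2}/\kappa)+\frac12\Tr\log\max(C,\kappa/L^{2}).\]
By Lemma \ref{L:RBS} and \eqref{E:sub}, $H(w)=h(w)\leq H(\alpha)+h(w\,|\,\cF)$. Bounding the last term by Lemma \ref{L:integer} and rearranging,
\[0\leq H(\alpha)+\frac12\Tr\log\max(C,\kappa/L^{2})+k\log\frac{\vartheta(\kappa)}{\sqrt{2\pi\kappa}}+\frac k2\left[\Big(1+\frac{1}{2\sqrt\kappa}\Big)^{2}-1\right].\]
Let $L\to\infty$, using monotone convergence, and then let $\kappa\to\infty$.

\emph{Step 2: We show that $\theta^{-1}\|f-\EE_{\cF}f\|_{2}^{2}\geq\theta^{-1}D_{f}(\theta)+2r_{f}(\theta)+\Tr\log C$.} Let $S_{n}=\min(S,n)$ and $A=\max(S_{n}/\theta,1)$. For $\eta>0$ apply the inequality $x\geq1+\log x$ to $A^{1/2}(C+\eta)A^{1/2}$, use \eqref{E:FK}, and let $\eta\to0$. This yields
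\[\Tr(AC)\geq k+\Tr\log A+\Tr\log C.\]
Since $A-S_{n}/\theta=1-\min(S_{n}/\theta,1)\geq0$ and $C\leq1$,
\[\theta^{-1}\Tr(S_{n}C)\geq\Tr(AC)-\Tr(A-S_{n}/\theta)\geq\Tr\min(S_{n}/\theta,1)+\Tr\log A+\Tr\log C.\]
As $n\to\infty$ we have $\Tr(S_{n}C)=\sum_{j}\|VS_{n}^{1/2}\delta_{j}\|_{2}^{2}\to\|f-\EE_{\cF}f\|_{2}^{2}$. The first two terms on the right converge to $\theta^{-1}D_{f}(\theta)$ and $2r_{f}(\theta)$. This proves Step 2.

Combining the two steps, every finite partition $\alpha$ satisfies
\[H(\alpha)\geq r_{f}(\theta)-\frac{\|f-\EE_{\sg(\alpha)}f\|_{2}^{2}-D_{f}(\theta)}{2\theta}.\]
Thus $R_{f}(D_{f}(\theta))\geq r_{f}(\theta)$, and equality holds by part (i).

Now suppose that $\Gamma$ is not RBS, so that $h_{\sup}<\infty$ by Theorem \ref{T:known}(iv). Approximate $\xi$ by a function of $b(e)$ with finitely many values. The factor this function generates is Bernoulli, so it has generating partitions of entropy less than $h_{\sup}+\eps$ for every $\eps>0$. Passing to finite coarsenings shows that $R_{\xi}(D)\leq h_{\sup}$ for all $D$. But $r_{\xi}(\theta)=\frac k2\log^{+}(1/\theta)\to\infty$ as $\theta\to0$.
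\end{proof}

\begin{proof}[Proof of Corollary \ref{C:det}]
For a suitable $k$, the matrix $A^{*}A$ acts by right convolution as an element of $\cM$. Its powers send each $\delta_{j}$ to a finitely supported integer vector. Let $P$ be the projection onto its kernel and $d=\Tr P$.

Consider the Bernoulli shift with uniform base $\{-M,\dots,M\}^{k}$, where $M\geq2$, and let $w(b)=b(e)$. Put $\rho^{2}=M(M+1)/3$, so that $\rho^{-1}T_{w}$ extends to an isometry on $\cE$. Fix $n\in\NN$ and define
\[z=(T_{w}(A^{*}A)^{n}\delta_{j})_{j},\qquad v=(T_{w}P\delta_{j})_{j}.\]
Then $z$ takes values in $\ZZ^{k}$, and $S_{z}=\rho^{2}(A^{*}A)^{2n}$. Also $S_{v}=\rho^{2}P$, so $r_{v}(1)=d\log\rho$ and $D_{v}(1)=d$. The closure of the range of $(A^{*}A)^{n}$ is $(1-P)\cE$, so $w'=w-v$ is $\sg(z)$-measurable.

Since $\Gamma$ is RBS, $h(w)=k\log(2M+1)\geq k\log\rho$. By \eqref{E:sub}, Corollary \ref{C:bounds}(iii), and Lemma \ref{L:integer} with $\theta=1$,
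\[k\log\rho\leq h(z)+h(w\,|\,\sg(z))\leq\frac12\int\log(1+2\pi\ee\rho^{2}s^{2n})\,d\nu(s)+d\log\rho+ck,\]
where $c$ is an absolute constant. As $\nu((0,\infty))=k-d$, this says that
\[0\leq\frac12\int_{(0,\infty)}\log(\rho^{-2}+2\pi\ee s^{2n})\,d\nu(s)+ck.\]
Letting $M\to\infty$ gives, by monotone convergence,
\[0\leq n\int_{(0,\infty)}\log s\,d\nu(s)+\frac k2\log(2\pi\ee)+ck.\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\subsection{Mixing of All Orders}

\begin{definition}
Let $\cF\subseteq\cG$ be invariant $\sigma$-algebras. We say that $\cG$ is \emph{mixing of all orders over $\cF$} if for every $d\geq1$ and all bounded, real, $\cG$-measurable $f_{0},\dots,f_{d}$ we have
\[\Big\|\EE_{\cF}\Big(\prod_{i=0}^{d}g_{i}f_{i}\Big)-\prod_{i=0}^{d}g_{i}\EE_{\cF}f_{i}\Big\|_{2}\to0\]
when $g_{i}^{-1}g_{j}\to\infty$ for all $i\neq j$. If $\cG=\cB_{X}$ we say this of the action. If also $\cF$ is trivial, this is the usual notion of mixing of all orders.
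\end{definition}

In Lemma \ref{L:closable}(ii), linear combinations of noisy observations recovered a function from an arbitrarily faint signal. We now do the same with products.

\begin{proposition}\label{P:mixing}
Let $\Gamma\actson(X,\mu)$ be free, with outer Rokhlin Pinsker algebra $\Pi$. Then every invariant $\sigma$-algebra $\cG$ is mixing of all orders over $\cF=\cG\cap\Pi$.
\end{proposition}

\begin{proof}
Write each $f_{i}$ as $\EE_{\cF}f_{i}+(f_{i}-\EE_{\cF}f_{i})$ and expand. After relabelling and translating, it suffices to treat the case $\EE_{\cF}f_{0}=0$ and $g_{0}=e$. If the conclusion fails, there are $\delta>0$ and $g_{i,n}\in\Gamma$, with $g_{i,n}\to\infty$ and $g_{i,n}^{-1}g_{j,n}\to\infty$ for $i\neq j$, such that
\[P_{n}=\prod_{i=1}^{d}g_{i,n}f_{i},\qquad c_{n}=\EE_{\cF}(f_{0}P_{n})\]
satisfy $\|c_{n}\|_{2}^{2}\geq\delta$. Passing to a subsequence, we may assume that the elements $g_{i,n}$, for $1\leq i\leq d$ and $n\geq1$, are all distinct. We may also assume that the uniformly bounded functions $c_{n}P_{n}$ converge weakly in $L^{2}$ to a $\cG$-measurable function $v$. Then
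\[\ip{f_{0},v}=\lim_{n}\ip{f_{0}P_{n},c_{n}}=\lim_{n}\|c_{n}\|_{2}^{2}\geq\delta.\]
It remains to show that $v$ is $\Pi$-measurable, as this contradicts $\EE_{\cF}f_{0}=0$.

Let $\eps>0$ and $f=(f_{1},\dots,f_{d})$. Apply Lemma \ref{L:simulate} to $\eta f$ with $\eta>0$ small. We get $B,\alpha,N$ such that $H(\alpha)<\eps$ and $z=f+\eta^{-1}N$ is measurable for $\sg(\alpha)\vee\cB_{B}$. Put $Q_{n}=\prod_{i=1}^{d}g_{i,n}z_{i}$. Since the $g_{i,n}$ are distinct, the variables $Q_{n}-P_{n}$ are conditionally independent given $\cB_{X}$, with conditional mean zero and uniformly bounded conditional variance. So $c_{n}(Q_{n}-P_{n})$ is a bounded orthogonal sequence in $L^{2}(X\times B)$, and it tends weakly to zero. Hence $c_{n}Q_{n}\to v$ weakly.

Closed subspaces are weakly closed, so $v$ is measurable for $\sg(\alpha)\vee\cB_{B}\vee\cF$. As $\eps$ is arbitrary, Proposition \ref{P:derandomize} and Lemma \ref{L:zero} give $h(v\,|\,\cF)=0$. Since $h(\cF)=0$, we conclude from \eqref{E:sub} that $h(v)=0$.
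\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mixing}]
Part (i) is Proposition \ref{P:mixing} with $\cG=\cB_{X}$.

For (ii), let $\mathfrak S$ be the family of invariant $\sigma$-algebras over which $\cB_{X}$ is mixing of all orders. It contains $\cB_{X}$. If $\cG\in\mathfrak S$ and $\cF\subseteq\cG$ is invariant, then $\EE_{\cF}=\EE_{\cF}\EE_{\cG}$ shows that
\begin{equation}\label{E:transitive}
\Big\|\EE_{\cF}\Big(\prod_{i}g_{i}f_{i}\Big)-\EE_{\cF}\Big(\prod_{i}g_{i}\EE_{\cG}f_{i}\Big)\Big\|_{2}\to0.
\end{equation}
This has two consequences. First, if $\cG\in\mathfrak S$ is mixing of all orders over $\cF$, then $\cF\in\mathfrak S$. Second, let $\cF$ be the intersection of a chain in $\mathfrak S$. Then $\EE_{\cG}\to\EE_{\cF}$ strongly as $\cG$ decreases along the chain. If $|f_{i}|\leq1$, the second term in \eqref{E:transitive} is within $\sum_{i}\|\EE_{\cG}f_{i}-\EE_{\cF}f_{i}\|_{2}$ of $\prod_{i}g_{i}\EE_{\cF}f_{i}$, uniformly in the $g_{i}$. So again $\cF\in\mathfrak S$.

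By Zorn's Lemma $\mathfrak S$ has a minimal element. Let $Y$ be the corresponding factor. Apply Proposition \ref{P:mixing} to the free action $Y\times B_{0}$ with $\cG=\cB_{Y}$. By the first consequence above and minimality, $\cB_{Y}$ is contained in the outer Rokhlin Pinsker algebra of $Y\times B_{0}$. Thus $h_{\Sigma}(Y)\leq0$ by \eqref{E:sofic}. If every nontrivial factor of $X$ has positive entropy, then $Y$ is trivial and the action is mixing of all orders.
\end{proof}

\end{document}
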